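\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Aut}{\mathbf{Aut}}
\newcommand{\Str}{\mathbf{Str}}
\newcommand{\Isom}{\mathbf{Isom}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}

\title{Groups of type $\mathrm F_4$ are rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every simple algebraic group of type $\mathrm F_4$, over any field, is a rational variety. In particular it is $R$-trivial, which was known only for special classes of Albert algebras. We also prove rationality for the structure group and the norm isometry group of every Albert algebra, and for the groups with Tits index $\mathrm E^{78}_{7,1}$ or $\mathrm E^{78}_{8,2}$. Along the way we establish the weak Skolem--Noether property for isotopic embeddings of cubic \'etale algebras into Albert algebras.
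\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field. The simple $K$-groups of type $\mathrm F_4$ are the groups $\Aut(A)$, where $A$ is an Albert algebra over $K$. A connected linear algebraic group $H$ is \emph{rational} if it is $K$-birational to an affine space. It is \emph{$R$-trivial} if $H(F)/R=1$ for all field extensions $F/K$. Rational groups are $R$-trivial \cite{CTS}.

\subsection*{Previous results}
Alsaody, Chernousov and Pianzola \cite{ACP1} proved that $\Aut(A)$ is $R$-trivial if $A$ is a first Tits construction and $\operatorname{char}K\ne2,3$. Thakur \cite{Th1} proved this independently in all characteristics. The strongest results I know are in Thakur's paper \cite{Th2}:
\begin{itemize}
\item $\Aut(A)$ is $R$-trivial if all isotopes of $A$ are isomorphic;
\item if $K$ contains the cube roots of unity, then every $A$ has some isotope with $R$-trivial automorphism group.
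\end{itemize}
Isotropic groups of type $\mathrm F_4$ are rational; see \cite{CP,Tha} for this and related cases. To my knowledge, neither rationality nor stable rationality of $\Aut(A)$ had been proved for division algebras $A$, even for first Tits constructions.

The structure group $\Str(A)$ is $R$-trivial for every $A$, by Alsaody--Chernousov--Pianzola \cite{ACP2} and Thakur \cite{Th4}. This settled the Tits--Weiss conjecture, and the Kneser--Tits conjecture for $\mathrm E^{78}_{7,1}$ and $\mathrm E^{78}_{8,2}$.

\subsection*{New results}
In the following statements $K$ is an arbitrary field, of any characteristic, and $A$ is an arbitrary Albert $K$-algebra.

\begin{mainthm}\label{A}
Every simple $K$-group of type $\mathrm F_4$ is $K$-rational. In particular it is $R$-trivial.
\end{mainthm}

This removes all hypotheses from the theorems of \cite{ACP1,Th1,Th2} and strengthens their conclusion. We deduce it from a result on simply connected groups of type $\mathrm D_4$. These groups are trialitarian when $L$ is a field.

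\begin{mainthm}\label{B}
For every cubic \'etale subalgebra $L\subset A$, the group $\Aut(A/L)$ of automorphisms fixing $L$ pointwise is $K$-rational.
\end{mainthm}

The same method strengthens the $R$-triviality theorem of \cite{ACP2,Th4}.

\begin{mainthm}\label{C}
The structure group $\Str(A)$, the simply connected group $\Isom(A)$ of norm isometries, and the adjoint group $\Str(A)/\Gm$ are $K$-rational. So is every simple $K$-group with Tits index $\mathrm E^{78}_{7,1}$ or $\mathrm E^{78}_{8,2}$.
\end{mainthm}

For Theorem \ref{C} we need the weak Skolem--Noether property for isotopic embeddings. Garibaldi and Petersson \cite{GP} proved the next statement for embeddings into $A$ itself, and asked whether it holds in general. The question is also recorded as open in the introduction of \cite{ACP2}.

\begin{mainthm}\label{D}
Let $L$ be a cubic \'etale $K$-algebra, and let $\iota,\iota'$ be unital embeddings of $L$ into two isotopes of $A$. Then there are $g\in\Str(A)(K)$ and $w\in L$ of norm $1$ such that $g(\iota'(l))=\iota(wl)$ for all $l\in L$.
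\end{mainthm}

\subsection*{Method}
The group $G=\Aut(A/L)$ acts on $V=L^\perp$. It preserves a quadratic map $Q\colon V\to L$ and a cubic form $N$. Fix a suitable $e\in V$, and consider the following variant of the Cayley transform:
\[
g\longmapsto v=(g-1)^{-1}e .
\]
Since $gv=v+e$, we have $Q(v+e)=Q(v)$ and $N(v+e)=N(v)$. The leading terms cancel, so these equations define a quadric in an affine space. The fibres of the map are generically torsors under groups of type $\mathrm A_2$, and they are trivial by the Skolem--Noether theorem for $9$-dimensional subalgebras.

Theorems \ref{A} and \ref{B} are proved in Sections \ref{s:witt}--\ref{s:F4}, independently of the later sections. The use of fixed cubic subalgebras, of $9$-dimensional subalgebras, and of the outer automorphisms attached to a cyclic cubic subfield follows \cite{ACP2,GP,Th2,Th4}.

\section{Preliminaries}

We write $F_s$ and $\ov F$ for a separable and an algebraic closure of a field $F$. Stabilizers, transporters and fibres are scheme-theoretic. The notation $X\sim Y$ means that $X$ and $Y$ are $K$-birational.

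Over a finite field, the groups in Theorems \ref{A}--\ref{C} are split, or quasi-split and simply connected. A Borel subgroup then contains a quasi-trivial maximal torus, and the big cell shows that the group is rational. So \emph{we assume from now on that $K$ is infinite}. Finite fields reappear only in the proof of Theorem \ref{D}.

\subsection{Rationality}
We use the following standard facts; see \cite{Bo,Vo}.
\begin{itemize}
\item A connected reductive group over an infinite field has a dense set of rational points.
\item A connected reductive group of rank at most $2$ is rational. (The variety of maximal tori is rational, and so is every torus of dimension at most $2$.)
\item A variety of parabolic subgroups that has a rational point is rational.
\item A geometrically integral quadric with a smooth rational point is rational.
\end{itemize}

\begin{lemma}\label{l:fib}
Let $\varphi\colon X\to Y$ be a morphism of geometrically integral $K$-varieties, and let $d=\dim X-\dim Y$. Suppose that, for every field $F/K$ and every $y\in Y(F)$, the fibre $X_y$ is an open subscheme, possibly empty, of an $F$-rational variety of dimension $d$. Then $\varphi$ is dominant and $X\sim Y\times\Aff^d$.
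\end{lemma}

\begin{proof}
The fibres have dimension at most $d$, so $\varphi$ is dominant. The generic fibre is therefore nonempty, and it is rational over $K(Y)$.
\end{proof}

\subsection{Albert algebras}
General references are \cite{GPR,KMRT,Pe2}. Jordan algebras are quadratic Jordan algebras, and subalgebras are unital. An Albert algebra $A$ has a cubic norm $N$, a quadratic adjoint $x\mapsto x^\#$ with polarization $x\times y$, and a nondegenerate bilinear trace $\langle x,y\rangle$. The trilinear form $\langle x\times y,z\rangle$ is symmetric, and $N(U_ax)=N(a)^2N(x)$. A linear bijection between Albert algebras is an isomorphism if and only if it preserves the unit and the norm.

The group $\Str(A)$ of similarities of $N$ is connected reductive. We write $\nu$ for the multiplier, so that $\Isom(A)=\ker\nu$. If $N(p)\neq0$, we write $A^{[p]}$ for the isotope of $A$ with unit $p$. It has the same underlying space as $A$, and its norm is $N(p)^{-1}N$. Thus each $h\in\Str(A)(K)$ is an isomorphism $A\to A^{[h(1)]}$.

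Fix a cubic \'etale subalgebra $L\subset A$, and put
\[
V=L^\perp,\qquad G=\Aut(A/L).
\]
Then $A=L\oplus V$. Let $C$ be the split octonion algebra, with norm $n$, trace $\tr$ and conjugation $x\mapsto\bar x$. Over $K_s$ we identify $A$ with the algebra $H_3(C)$ of hermitian matrices, in such a way that $L$ is the diagonal and $V=C^3$. Let $\eps_1,\eps_2,\eps_3$ be the diagonal idempotents. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. In these coordinates
\begin{align}
N(\xi;v)&=\xi_1\xi_2\xi_3-\sum_i\xi_i\,n(v_i)+\tr(v_1v_2v_3),\label{e:norm}\\
(\xi;v)^\#&=\bigl(\xi_j\xi_k-n(v_i)\,;\ \ov{v_jv_k}-\xi_iv_i\bigr)_i.\label{e:adj}
\end{align}
The trilinear form $\tr(xyz)$ does not depend on the bracketing and is cyclically symmetric.

The space $V$ is a free $L$-module of rank $8$ under $lv=-l\times v$. Let $Q(v)$ be minus the $L$-component of $v^\#$. Both structures are defined over $K$, and in coordinates
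\[
lv=(l_iv_i)_i,\qquad Q(v)=(n(v_i))_i,\qquad N(v)=\tr(v_1v_2v_3).
\]
We write $Q(v,w)$ for the polar form of $Q$. Note that $Q(lv)=l^2Q(v)$ and $N(lv)=N(l)N(v)$.

Over $K_s$, the group $G$ consists of the triples $(g_1,g_2,g_3)$ of isometries of $n$ that preserve $\tr(v_1v_2v_3)$. This group is $\mathbf{Spin}_8$, and $V$ is the sum of its vector representation and its two half-spin representations. See \cite[\S\S35, 38]{KMRT}, and \cite{Al,AG} for arbitrary characteristic.

\subsection{Two cited theorems}

\begin{theorem}[Parimala--Sridharan--Thakur, Petersson]\label{t:ext}
Let $A$ and $A'$ be isotopic Albert algebras over a field $F$. Let $S\subset A$ and $S'\subset A'$ be subalgebras that become isomorphic to $M_3(\ov F)^+$ over $\ov F$. Then every isomorphism $S\to S'$ extends to an isomorphism $A\to A'$.
\end{theorem}

Such an $S$ is the algebra $H(B,\tau)$ of symmetric elements in a central simple algebra of degree $3$ with unitary involution, where the centre of $B$ may be split. The conclusion holds whenever $A$ and $A'$ have the same invariants $f_3$ and $g_3$. This is the classification theorem, together with the Skolem--Noether theorem, of \cite{PST}. For arbitrary characteristic see \cite[\S5, in particular Thm.~5.2]{Pe1}. Isotopic algebras have the same $f_3$ and $g_3$ by \cite[Cor.~60]{Pe2}. Theorems \ref{A} and \ref{B} use only the case $A'=A$, which is the Skolem--Noether theorem for $9$-dimensional subalgebras.

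Call $L$ \emph{cyclic} if the Galois group permutes $\eps_1,\eps_2,\eps_3$ through the alternating group. Thus $L$ is $K^3$ or a cyclic cubic field. A reduced Albert algebra contains $K^3$, so the content of the next theorem is the case of division algebras. It is used only for Theorem \ref{C}.

\begin{theorem}[Thakur \cite{Th3}]\label{t:cyc}
Every Albert algebra has an isotope that contains a cyclic cubic \'etale subalgebra.
\end{theorem}

\section{A Witt theorem}\label{s:witt}

Call $v\in V$ \emph{regular} if
\[
N(Q(v))\ne0\qquad\text{and}\qquad N(v)^2\ne4N(Q(v)).
\]
The regular vectors form a dense open subset of $V$, stable under $G$ and $L^\times$. Let $G_v$ be the stabilizer of $v$, and let $S_v$ be the subalgebra of $A$ generated by $L$ and $v$. The formation of $S_v$ commutes with field extensions.

Write $C$ as the algebra of Zorn vector matrices. Let $E\subset C$ be its $2$-dimensional diagonal subalgebra, and let $E^1\simeq\Gm$ be the group of elements of norm $1$ in $E$. We embed $\Aut(C)$ diagonally in $G_{K_s}$. The subgroup scheme $\Aut(C/E)$ is $\SL_3$. It acts on $E^\perp$ by the sum of the standard representation and its dual.

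For $a\in C$ with $n(a)=1$, put
\begin{equation}\label{e:tau}
\tau_a(x,y,z)=(ax,\ ya,\ \bar az\bar a),\qquad
\tau'_a(x,y,z)=(\bar ax\bar a,\ ay,\ za).
\end{equation}
These maps lie in $G$, by the Moufang identity $(ax)(ya)=a(xy)a$ and cyclic symmetry.

\begin{lemma}\label{l:geom}
Let $F\supset K$ be algebraically closed, and let $v\in V_F$ be regular.
\begin{enumerate}
\item[(a)] If $Q(v)=1$, then $v$ is $G(F)$-conjugate to $(1,1,z)$ for some $z\in E^1$.
\item[(b)] Every $w\in V_F$ with $Q(w)=Q(v)$ and $N(w)=N(v)$ is $G(F)$-conjugate to $v$.
\item[(c)] $G_v\simeq\SL_3$ as a group scheme, and $S_v\simeq M_3(F)^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by $L_F^\times$ commutes with $G$ and does not change $S_v$. So we may assume $Q(v)=1$ throughout.

Applying $\tau_{\bar v_1}$, we may assume $v_1=1$. The equations $\tr(a)=\tr(av_2)=0$ define a subspace of $C$ of dimension at least $6$. It is not totally isotropic, so it contains some $a$ with $n(a)=1$. The element $b=\ov{av_2}$ also has trace $0$ and norm $1$. Hence $\bar a^2=\bar b^2=-1$ and $b(av_2)=1$. It follows that $\tau'_b\tau'_av=(1,1,z)$, where $n(z)=1$ and $\tr(z)=N(v)$.

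By regularity $\tr(z)^2\neq4$, so $F[z]\simeq F\times F$ is a composition subalgebra. Isomorphisms between composition subalgebras extend to automorphisms of $C$ \cite[\S1.7]{SV}. So we can move $z$ into $E$, and the $\Aut(C)(F)$-orbit of $z$ is determined by $\tr(z)$. This proves (a) and (b).

For (c) take $v=(1,1,z)$ with $F[z]=E$. Let $(g_1,g_2,g_3)$ be a point of $G_v$ with values in any commutative $F$-algebra. Invariance of the trilinear form says that
\[
g_1(x)g_2(y)=g'(xy),\qquad\text{where } g'(x)=\ov{g_3(\bar x)}.
\]
Setting $x=1$, and then $y=1$, gives $g_1=g_2=g'$. This map is thus an automorphism of $C$. It commutes with conjugation, so it equals $g_3$, and it fixes $z$. Hence $G_v=\Aut(C/E)=\SL_3$.

Finally, $S_v$ contains the diagonal, and hence the three Peirce components of $v$. Together these generate $H_3(E)\simeq M_3(F)^+$.
\end{proof}

\begin{lemma}\label{l:desc}
Let $F/K$ be a field extension and let $v\in V_F$ be regular. Suppose that $h\in\Str(A)(F_s)$ maps $L_F+Fv$ into $A_F$. Then the coset $h\,G_v(F_s)$ contains an element of $\Str(A)(F)$.
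\end{lemma}

\begin{proof}
The isotope $A'=A_F^{[h(1)]}$ is defined over $F$. Let $S'\subset A'$ be the subalgebra generated by $h(L_F+Fv)$. Then $h$ restricts to an isomorphism $S_v\otimes F_s\to S'\otimes F_s$. This isomorphism agrees with each of its Galois conjugates on the generating set $L_F+Fv$. So it is defined over $F$.

By Lemma \ref{l:geom}(c) and Theorem \ref{t:ext}, it extends to an isomorphism $h'\colon A_F\to A'$. The similarity $h^{-1}h'$ fixes $v$ and fixes $L$ pointwise. In particular it fixes $1$, so it is an automorphism and lies in $G_v(F_s)$.
\end{proof}

\begin{proposition}\label{p:witt}
Let $F/K$ be a field extension. Let $v,w\in V_F$ be regular, with $Q(v)=Q(w)$ and $N(v)=N(w)$. Then the transporter $\{g\in G_F: gv=w\}$ is an $F$-rational variety of dimension $8$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:geom}, the transporter is a torsor under $G_v$, which is a smooth group of type $\mathrm A_2$. So it has an $F_s$-point. By Lemma \ref{l:desc} it has an $F$-point. It is therefore isomorphic to $G_v$, which is rational because it has rank $2$.
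\end{proof}

\section{Proof of Theorem \ref{B}}\label{s:D4}

Let $G^\circ\subset G$ be the open subset on which $g-1$ is invertible on $V$. (In this paper the superscript $\circ$ always denotes an open subset.) It is nonempty, because $0$ is not a weight of $V$. Choose $g_0\in G^\circ(K)$. Since $g_0-1$ is bijective and $K$ is infinite, we can choose a regular $v_0\in V$ such that
\begin{equation}\label{e:e}
e:=(g_0-1)v_0\quad\text{is regular and}\quad N(e)\neq0.
\end{equation}
Define a closed subscheme of $V$ by
\[
Z=\{v\in V:\ Q(v+e)=Q(v),\ \ N(v+e)=N(v)\},
\]
and let $Z^{\reg}\subset Z$ be the open subset of regular vectors.

\begin{lemma}\label{l:Z}
$Z$ is a geometrically integral quadric hypersurface in an affine space of dimension $21$.
\end{lemma}

\begin{proof}
The first equation reads $Q(v,e)=-Q(e)$. Since $Q(e)$ is invertible and the polar form is nondegenerate, the linear map $Q(\,\cdot\,,e)\colon V\to L$ is surjective. So this equation defines an affine subspace of dimension $21$. Over $\ov K$ its direction is $e_1^\perp\oplus e_2^\perp\oplus e_3^\perp$.

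The polynomial $N(v+e)-N(v)$ has degree at most $2$, and its quadratic part is
\[
\tr(v_1v_2e_3)+\tr(v_1e_2v_3)+\tr(e_1v_2v_3).
\]
Since $n(e_3)\ne0$, the pairing $(v_1,v_2)\mapsto\tr(v_1v_2e_3)$ is perfect on $C\times C$. It therefore has rank at least $6$ on $e_1^\perp\times e_2^\perp$. So the quadratic part, restricted to $e_1^\perp\oplus e_2^\perp\oplus e_3^\perp$, is not a product of two linear forms. The equation of $Z$ in the affine subspace is thus absolutely irreducible of degree $2$.
\end{proof}

\begin{proposition}\label{p:Z}
The quadric $Z$ is rational, and $G\sim Z\times\Aff^8$.
\end{proposition}

\begin{proof}
Define $\varphi\colon G^\circ\to V$ by $\varphi(g)=(g-1)^{-1}e$. For points with values in any commutative $K$-algebra,
\begin{equation}\label{e:cayley}
\varphi(g)=v\iff gv=v+e .
\end{equation}
Since $G$ preserves $Q$ and $N$, the morphism $\varphi$ factors through $Z$. The open set $\varphi^{-1}(Z^{\reg})$ contains $g_0$, so it is geometrically integral of dimension $28$.

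Let $v\in Z^{\reg}(F)$. The vectors $v$ and $v+e$ have the same invariants $Q$ and $N$, so both are regular. By \eqref{e:cayley}, the fibre of $\varphi$ over $v$ is open in the transporter from $v$ to $v+e$. By Proposition \ref{p:witt}, this transporter is $F$-rational of dimension $8$. Since $\dim Z=20$, Lemma \ref{l:fib} shows that $\varphi$ is dominant and that $G\sim Z\times\Aff^8$.

The set $G^\circ(K)$ is dense in $G$, so $Z(K)$ is dense in $Z$. Hence the quadric $Z$ has a smooth $K$-point, and it is rational.
\end{proof}

This proves Theorem \ref{B}.

\section{Proof of Theorem \ref{A}}\label{s:F4}

Let $H=\Aut(A)$. The elements $x\in A$ with separable generic minimal polynomial form a dense open subset. For such an $x$, the subalgebra $K[x]$ is cubic \'etale with basis $1,x,x^2$. So the stabilizer of $x$ in $H$ is $\Aut(A/K[x])$. The same holds over every extension of $K$.

Choose such an element $x_0\in A$, and use the previous notation with $L=K[x_0]$. Let $\pr\colon A\to V$ be the projection along $L$. Let
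\[
\Lambda=x_0+V\simeq\Aff^{24},
\]
and let $\Lambda^\circ\subset\Lambda$ be the open subset of elements with separable generic minimal polynomial. We show that a general element of $H$ has exactly one fixed point in $\Lambda$.

First, every $h\in H(\ov K)$ satisfies
\begin{equation}\label{e:fix}
\dim\ker(h-1)\ge3 .
\end{equation}
Indeed, $G$ and $H$ both have rank $4$, so $G$ contains a maximal torus of $H$. Every semisimple element of $H(\ov K)$ is therefore conjugate to one that fixes $L$ pointwise. The semisimple elements are dense, and \eqref{e:fix} is a closed condition.

Let $H^\circ\subset H$ be the open subset on which $\pr\circ(h-1)$ restricts to an automorphism of $V$. It contains the element $g_0$ of Section \ref{s:D4}. For a point $h$ of $H^\circ$, with values in any commutative $K$-algebra, the equation $\pr((h-1)x)=0$ has a unique solution $x=\psi(h)$ in $\Lambda$. This defines a morphism $\psi\colon H^\circ\to\Lambda$ with $\psi(g_0)=x_0$.

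For $h\in H^\circ(\ov K)$, the kernel of $\pr\circ(h-1)\colon A\to V$ has dimension $3$ and contains $\ker(h-1)$. By \eqref{e:fix} the two kernels are equal, so $h\psi(h)=\psi(h)$. Since $H^\circ$ is smooth, this is an identity of morphisms. Hence, for points $h$ of $H^\circ$ and $x$ of $\Lambda$ with values in any commutative $K$-algebra,
\[
\psi(h)=x\iff hx=x .
\]

So the fibre of $\psi$ over $x\in\Lambda^\circ(F)$ is open in $\Aut(A_F/F[x])$. By Theorem \ref{B}, applied over $F$, this group is $F$-rational of dimension $28=52-24$. Lemma \ref{l:fib}, applied to $\psi^{-1}(\Lambda^\circ)\to\Lambda^\circ$, gives
\[
H\sim\Lambda\times\Aff^{28}\simeq\Aff^{52}.
\]
This proves Theorem \ref{A}.

\section{Triangles, and the proof of Theorem \ref{D}}\label{s:tri}

Let $L\subset A$ again be any cubic \'etale subalgebra. Let $T=R_{L/K}\Gm$, and let $T^1\subset T$ be the norm-one torus. For $t\in T$ define
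\[
m_t(l+v)=N(t)t^{-2}l+tv\qquad(l\in L,\ v\in V).
\]
By \eqref{e:norm}, $m_t$ is a similarity with $\nu(m_t)=N(t)$. If $t$ is a scalar, then $m_t$ is multiplication by $t$. The map $t\mapsto m_t$ embeds $T$ in $\Str(A)$ as a torus commuting with $G$. The intersection $T\cap G=\{t: t^2=1,\ N(t)=1\}$ is the centre of $G$. Put
\[
M=T\cdot G,\qquad M^1=T^1\cdot G,\qquad \ov G=M/T=M^1/T^1 .
\]
Thus $\ov G$ is the adjoint group of $G$.

An element $y\ne0$ of $A$ has \emph{rank one} if $y^\#=0$. This property is unchanged in isotopes. The lines of rank one form a variety $P$ of parabolic subgroups of $\Str(A)$, a twisted form of the Cayley plane. A \emph{triangle} is a triple $y=(y_1,y_2,y_3)$ of rank-one elements such that
\[
f(y):=N(y_1+y_2+y_3)\ne0 .
\]
For rank-one elements $f(y)=\langle y_1\times y_2,y_3\rangle$, so $N(\sum l_iy_i)=l_1l_2l_3f(y)$.

Let $Y$ be the smooth $K$-subvariety of $A\otimes_KL$ whose geometric points are the elements $\sum y_i\otimes\eps_i$ with $y$ a triangle. Thus $Y(F)$ is the set of triangles over $F_s$ whose vertices are permuted by the Galois group in the same way as the $\eps_i$. For example, $\eps=(\eps_1,\eps_2,\eps_3)$ lies in $Y(K)$.

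The torus $T$ acts freely on $Y$ by scaling the vertices, and the quotient $X$ is open in $R_{L/K}(P_L)$. The point $\eps$ gives an $L$-point of $P$. So $P$ is rational over each factor field of $L$, and \emph{$X$ is $K$-rational}. By Hilbert's Theorem 90, the map $Y(F)\to X(F)$, $y\mapsto[y]$, is surjective. The group $\Str(A)$ acts on $Y$ and on $X$.

\begin{lemma}\label{l:frame}
\begin{enumerate}
\item[(a)] Let $y\in Y(F)$ and $p=\sum y_i$. Then $l\mapsto\sum l_iy_i$ is an isomorphism from $L_F$ onto an $F$-subalgebra $L_y$ of $A_F^{[p]}$.
\item[(b)] $\Str(A)(\ov F)$ is transitive on $Y(\ov F)$.
\item[(c)] The stabilizer of $[\eps]\in X$ in $\Str(A)(\ov K)$ is $M(\ov K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map is defined over $F$, and it preserves units and norms. In the isotope, each $y_i$ has adjoint $0$ and trace $1$. Computing there, we get $y_j\times y_k=(y_j+y_k)^\#=(p-y_i)^\#=y_i$. So the map also preserves adjoints, and it is a homomorphism. It is injective because all $y_i$ are nonzero.

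(b) Over $\ov F$, both pairs $(A,\eps)$ and $(A^{[p]},y)$ are isomorphic to $H_3(C)$ with its diagonal idempotents.

(c) The map $t\mapsto N(t)t^{-2}$ is surjective on $T(\ov K)$. So an element that fixes $[\eps]$ can be multiplied by some $m_t$ so as to fix each $\eps_i$. It then lies in $G$. The converse is clear.
\end{proof}

Say that a triangle $y$ is \emph{inscribed} in a triangle $z$ if $y_i\in(z_j\times z_k)\times A$ for $i=1,2,3$. This relation is invariant under $\Str(A)$. Indeed, let $g^\vee$ be $\nu(g)$ times the inverse transpose of $g$. Then $ga\times gb=g^\vee(a\times b)$ and $g^\vee a\times g^\vee b=\nu(g)\,g(a\times b)$. For $z=\eps$, formula \eqref{e:adj} gives
\begin{equation}\label{e:side}
(\eps_j\times\eps_k)\times A=\eps_i\times A=\{(\xi;v):\ \xi_i=0,\ v_j=v_k=0\}.
\end{equation}

Suppose that $y$ is inscribed in $z$. Work in the isotope with unit $\sum z_i$, and let $v$ be the component of $\sum y_i$ in $L_z^\perp$. We say that $y$ is \emph{regularly inscribed} in $z$ if $v$ is regular with respect to $L_z$.

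\begin{lemma}\label{l:insc}
Let $y,z\in Y(F)$, with $y$ regularly inscribed in $z$. Then $[y]$ and $[z]$ are conjugate under $\Str(A)(F)$.
\end{lemma}

\begin{proof}
Replacing $(A_F,L_F)$ by the isotope with unit $\sum z_i$ and its subalgebra $L_z$, we may assume $z=\eps$. The vector $v$ is defined over $F$. By \eqref{e:side}, $y_i$ is the sum of a diagonal element and the $i$-th Peirce component of $v$. So all $y_i$ lie in $S_v\otimes F_s$.

By Lemma \ref{l:geom}(c) we can write $S_v=H(B,\tau)$, where $B$ has degree $3$ over a quadratic \'etale $F$-algebra $F'$. The $F$-group $R_{F'/F}\mathbf{GL}_1(B)$ acts on $S_v$ by $x\mapsto bx\tau(b)$. Over $F_s$ this is the action $x\mapsto b_1xb_2^{\mathsf T}$ of $\mathbf{GL}_3\times\mathbf{GL}_3$ on $M_3$, and we may take the $\eps_i$ to be the diagonal matrix units.

The $y_i$ are matrices of rank one with invertible sum. Hence $y_i=b_1\eps_ib_2^{\mathsf T}$ for some $b_1,b_2\in\mathbf{GL}_3(F_s)$ and all $i$. The stabilizer of the three lines spanned by the $\eps_i$ consists of the pairs of diagonal matrices. Over $F$ it is the torus of units of $L_F\otimes_FF'$, which has trivial $H^1$. So there is $b\in B^\times$ such that the map $\eta\colon x\mapsto bx\tau(b)$ sends $[\eps]$ to $[y]$.

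Now $\eta$ is an isomorphism from $S_v$ onto its isotope with unit $\eta(1)$, and this isotope is a subalgebra of $A_F^{[\eta(1)]}$. By Theorem \ref{t:ext}, $\eta$ extends to an element of $\Str(A)(F)$.
\end{proof}

\begin{proposition}\label{p:trans}
For every field extension $F/K$, the group $\Str(A)(F)$ is transitive on $X(F)$.
\end{proposition}

\begin{proof}
Two general triangles are inscribed in a common triangle, whose sides join their corresponding vertices. To make this precise, we use the standard identity
\[
(a\times b)^\#+a^\#\times b^\#=\langle a^\#,b\rangle b+\langle a,b^\#\rangle a.
\]
If $a^\#=0$, this identity and its linearization in $b$ give
\begin{equation}\label{e:rk1}
(a\times b)^\#=\langle a,b^\#\rangle a,\qquad (a\times b)\times(a\times c)=\langle a\times b,c\rangle a .
\end{equation}

For $x,y\in Y(F)$ put
\[
a_i=x_i\times y_i,\qquad z_i=a_j\times a_k .
\]
By \eqref{e:rk1}, $a_i^\#=z_i^\#=0$. The construction commutes with permutations of the indices. So if $N(\sum z_i)\neq0$, then $z\in Y(F)$. In that case \eqref{e:rk1} shows that the nonzero element $z_j\times z_k$ is a multiple of $a_i$. It also shows that $a_i\times(x_i\times c)=\langle a_i,c\rangle x_i$ for all $c$. Hence $x_i\in a_i\times A$, and likewise $y_i\in a_i\times A$. So $x$ and $y$ are both inscribed in $z$.

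Let $\Sigma\subset Y\times Y$ be the set of pairs $(x,y)$ such that $z$ is a triangle in which both $x$ and $y$ are regularly inscribed. It is stable under $\Str(A)$. It is open, because the isotope with unit $\sum z_i$, the projection onto $L_z^\perp$, and the maps $Q$ and $N$ on $L_z^\perp$ all depend regularly on the triangle $z$.

To see that $\Sigma$ is nonempty, work over $\ov K$. On the space \eqref{e:side} the adjoint is $(\xi_j\xi_k-n(v_i))\eps_i$. So the elements of this space with zero adjoint form an irreducible nondegenerate quadric cone. Take general points $x_i,y_i$ of the $i$-th cone. Then $x$ and $y$ are triangles, because this is an open condition and $(\eps_2,\eps_3,\eps_1)$ satisfies it. They are regularly inscribed in $\eps$, because the entries $v_i$ can be arbitrary. Finally, $x_i\times y_i$ is a nonzero multiple of $\eps_i$, so $[z]=[\eps]$. Rescaling the vertices of $\eps$ amounts to applying some $m_t$, which does not affect regularity. Thus $(x,y)\in\Sigma$.

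Now let $x,y\in Y(F)$ be arbitrary. By Lemma \ref{l:frame}(b), the open set $\{g\in\Str(A)_F:(x,gy)\in\Sigma\}$ is nonempty. Since $F$ is infinite, it contains an $F$-point $g$. By Lemma \ref{l:insc}, $[x]$ and $[gy]$ are conjugate under $\Str(A)(F)$ to the same point $[z]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Replacing $A$ by an isotope, we may assume that $\iota$ is the inclusion of a subalgebra $L\subset A$. Then $y=(\iota'(\eps_i))_i$ lies in $Y(K)$. There is $g\in\Str(A)(K)$ with $g[y]=[\eps]$. For infinite $K$ this is Proposition \ref{p:trans}. For finite $K$ it follows from Lemma \ref{l:frame}, which holds over every field, and from Lang's theorem for the connected group $M$.

Thus $g\iota'(l)=wl$ for some $w\in L^\times$. Replacing $g$ by $m_w^{-1}g$ replaces $w$ by $N(w)^{-1}w^3$, which has norm $1$.
\end{proof}

\section{The adjoint group of type $\mathrm D_4$}\label{s:adj}

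\begin{proposition}\label{p:adj}
If $L$ is cyclic, then $\ov G$ is $K$-rational.
\end{proposition}

We apply the method of Section \ref{s:D4} to an outer coset of $M^1$. Let $\pi\in\Aut(A)(K_s)$ be the cyclic shift
\[
\pi(\xi_1,\xi_2,\xi_3;v_1,v_2,v_3)=(\xi_2,\xi_3,\xi_1;v_2,v_3,v_1).
\]
Since $L$ is cyclic, $\rho=\pi|_L$ is defined over $K$. So the Galois conjugates of $\pi$ lie in $G\pi$, and the coset $M^1\pi=\pi M^1$ descends to a smooth $K$-subvariety $\Theta\subset\Isom(A)$. The quotient $\ov\Theta=T^1\backslash\Theta$ is a $\ov G$-torsor.

It suffices to prove that $\ov\Theta$ is rational. Indeed, it then has a $K$-point, so it is isomorphic to $\ov G$.

For $h\in\Theta$ and $t\in T$ we have $m_thm_t^{-1}=m_{t/\rho(t)}h$. The map $T\to T^1$, $t\mapsto t/\rho(t)$, is surjective. So on geometric points, the fibres of $\Theta\to\ov\Theta$ are the orbits of $T$ acting by conjugation.

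Keep $e$ and $Z$ as in Section \ref{s:D4}, and put
\[
\lambda(v)=-Q(e)^{-1}Q(v,e),\qquad s(v)=v+\lambda(v)e .
\]
Then $s$ is an $L$-linear involution of $V$ that preserves $Q$. Its $i$-th component $s_i$ is the reflection of $C$ in $e_i$. The first equation of $Z$ is $\lambda(v)=1$, so $s(v)=v+e$ on $Z$. Below, $h-s$ is regarded as an endomorphism of $V$.

\begin{lemma}\label{l:ker}
\begin{enumerate}
\item[(a)] For every $h\in\Theta(\ov K)$ we have $\ker(h-s)\ne0$.
\item[(b)] For some $h\in\Theta(\ov K)$, the space $\ker(h-s)$ is a line, spanned by a regular vector $w$ with $\lambda(w)$ invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $T$ commutes with $s$, we may conjugate by $T$ and assume $h\in G\pi$. Then $sh$ permutes the three copies of $C$ cyclically. So its fixed vectors correspond bijectively to the fixed vectors of the restriction $\sigma$ of $(sh)^3$ to the first copy. Now $\sigma$ is a product of three reflections and three elements of $\mathbf{SO}(n)$, so it is improper. In every characteristic, the Dickson invariant of $\sigma$ is the parity of $\operatorname{rank}(\sigma-1)$; see \cite[Ch.~11]{Ta}. This rank is therefore odd, and so it is less than $8$.

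(b) Multiplying $e$ by a unit of $L_{\ov K}$ leaves $s$ unchanged and multiplies $\lambda$ by a unit. Replacing $e$ by $ge$, with $g\in G(\ov K)$, conjugates $s$ by $g$, and $g$ normalizes $\Theta$. By \eqref{e:e} and Lemma \ref{l:geom}(a), we may therefore assume that $e=(1,1,z)$ with $z\in E^1$ and $\tr(z)\ne0$. The last condition says that $z^2\ne-1$. The reflection $s_i$ is the identity on $E^\perp$, and on $E$ it is $x\mapsto-e_i^2\bar x$.

Choose $w=(w_1,w_2,w_3)\in(E^1)^3$ such that
\[
(w_1w_2w_3)^2=-z^2,\qquad w_i^2\ne-e_i^2\quad(i=1,2,3).
\]
This is possible because $E^1(\ov K)\simeq\ov K^\times$. The vector $w$ is regular, since $Q(w)=1$ and $(w_1w_2w_3)^2\ne1$. The element $\lambda(w)$ is invertible, since $s_iw_i\ne w_i$ for each $i$. Moreover,
\[
\prod_i s_iw_i=-z^2(w_1w_2w_3)^{-1}=w_1w_2w_3 .
\]
So $sw$ is obtained from $\pi w$ by componentwise multiplication by some $a\in(E^1)^3$ with $a_1a_2a_3=1$.

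For $b,c\in E^1$, the element $d=\tau_b\tau'_c\in G(\ov K)$ given by \eqref{e:tau} acts on $E^3$ as multiplication by $(bc^{-2},bc,b^{-2}c)$. We choose $c$ with $c^3=a_2/a_1$ and put $b=a_2/c$. Then this triple is $a$, and $d\pi w=sw$. The element $d\pi$ preserves $E^3$ and $(E^\perp)^3$, and it commutes with $\SL_3=\Aut(C/E)$. Put
\[
h=d\pi\gamma,\qquad\gamma=\operatorname{diag}(r,r,r^{-2})\in\SL_3(\ov K).
\]
Then $hw=sw$.

On the first copy of $E$, the map $(sh)^3$ has the form $x\mapsto u\bar x$, so it is not the identity. Hence $\ker(h-s)\cap E^3=\ov Kw$. On $(E^\perp)^3$ we have $s=1$, while $\gamma$ commutes with $d\pi$ and has eigenvalues $r^{\pm1},r^{\pm2}$. So for all but finitely many $r$, the map $h-s$ is invertible on $(E^\perp)^3$.
\end{proof}

\begin{lemma}\label{l:outer}
For every $v\in Z^{\reg}(F)$, the scheme $\Omega_v=\{h\in\Theta_F:hv=v+e\}$ is an $F$-rational variety of dimension $8$.
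\end{lemma}

\begin{proof}
Put $q=Q(v)=Q(v+e)$. If $h=m_ug\pi$ with $u\in T^1$ and $g\in G$, then
\begin{equation}\label{e:outer}
Q(hv)=u^2\rho(q),\qquad N(hv)=N(v),\qquad h(l)=u^{-2}\rho(l)\quad(l\in L).
\end{equation}
Choose $u\in T^1(\ov F)$ with $u^2=q/\rho(q)$. Then $m_u\pi v$ has the same invariants as $v+e$. By Lemma \ref{l:geom}(b), $\Omega_v(\ov F)$ is nonempty.

Any point of $M^1$ can be written fppf-locally as $m_ug$. If it fixes $v$, then $u^2q=q$. So $u^2=1$ and $m_u\in G$. Thus the stabilizer of $v$ in $M^1$ is $G_v$, and $\Omega_v$ is a right $G_v$-torsor.

Since $G_v$ is smooth, there is $h\in\Omega_v(F_s)$. By \eqref{e:outer}, $h(l)=q^{-1}\rho(q)\rho(l)$. So $h$ maps $L_F+Fv$ into $A_F$. By Lemma \ref{l:desc}, $\Omega_v$ has an $F$-point. Hence $\Omega_v\simeq G_v$, which is rational.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:adj}]
Let $\Theta^\circ\subset\Theta$ be the set of those $h$ that have the property in Lemma \ref{l:ker}(b). By that lemma, it is a nonempty open subset. On it $h-s$ has constant rank, so $\ker(h-s)$ is a line subbundle of $V$. Conjugating $h$ by $m_t$ multiplies the kernel by $t$. So $\Theta^\circ$ is the preimage of an open subset $\ov\Theta^\circ\subset\ov\Theta$. Put
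\[
\Omega^\circ=\{(h,v)\in\Theta^\circ\times Z^{\reg}:\ hv=v+e\}.
\]

We claim that the projection $\Omega^\circ\to\ov\Theta^\circ$ is an isomorphism. For $h\in\Theta^\circ$, let $w$ be a local generator of $\ker(h-s)$, and put
\[
\kappa(h)=(m_thm_t^{-1},\ tw),\qquad\text{where } t=\lambda(w)^{-1}.
\]
This does not depend on the choice of $w$. Writing $\kappa(h)=(h',v)$, we have $\lambda(v)=1$ and $h'v=sv=v+e$. Since $h'$ preserves $N$, it follows that $v\in Z^{\reg}$. So $\kappa$ is a morphism $\Theta^\circ\to\Omega^\circ$.

The morphism $\kappa$ is invariant under conjugation by $T$. So it descends to a section $\ov\Theta^\circ\to\Omega^\circ$ of the projection. If $(h,v)$ is a point of $\Omega^\circ$, then $v$ generates $\ker(h-s)$ and $\lambda(v)=1$, so $\kappa(h)=(h,v)$. This proves the claim.

Thus $\Omega^\circ$ is geometrically integral of dimension $28$. The fibre of $\Omega^\circ\to Z^{\reg}$ over $v$ is open in $\Omega_v$. Lemmas \ref{l:fib} and \ref{l:outer} give $\ov\Theta\sim Z\times\Aff^8$. This is rational by Proposition \ref{p:Z}.
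\end{proof}

\section{Proof of Theorem \ref{C}}

The groups $\Str(A)$ and $\Isom(A)$ do not change when $A$ is replaced by an isotope. By Theorem \ref{t:cyc}, we may assume that $A$ contains a cyclic $L$. Then $\ov G$ is rational, by Proposition \ref{p:adj}.

\subsection{The structure group and the adjoint group}
Apply Proposition \ref{p:trans} to the generic point of $X$. It shows that the orbit map $\Str(A)\to X$, $g\mapsto g[\eps]$, has a section $\alpha$ over a dense open subset $X^\circ$. The preimage of $X^\circ$ is then the product of $X^\circ$ and the stabilizer of $[\eps]$. So this stabilizer is geometrically reduced, and by Lemma \ref{l:frame}(c) it equals $M$.

By Hilbert's Theorem 90, the $T$-torsor $M\to\ov G$ has a section $\beta$ over a dense open subset $\ov G^\circ$. For $m\in M$ we have $m(1)\in T$ and $\nu(m)=N(m(1))$. So after multiplying $\beta(\bar g)$ by $m_t$, where $t$ is the inverse of $\beta(\bar g)(1)$, we may assume $\nu\circ\beta=1$. We obtain an open immersion
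\begin{equation}\label{e:chart}
X^\circ\times T\times\ov G^\circ\longrightarrow\Str(A),\qquad(x,t,\bar g)\longmapsto\alpha(x)\,m_t\,\beta(\bar g).
\end{equation}
All three factors are rational, so $\Str(A)$ is rational.

The map \eqref{e:chart} is equivariant for the scalars $\Gm\subset T$, and $T/\Gm$ is open in the projective plane $\mathbb P(L)$. Hence $\Str(A)/\Gm\sim X\times\mathbb P^2\times\ov G$ is rational.

\subsection{The simply connected group}
Let $Y_1=\{y\in Y:f(y)=1\}$. It is a $T^1$-torsor over $X$, so it is geometrically integral. The map $(x,t)\mapsto(t_i\,\alpha(x)\eps_i)_i$ identifies $X^\circ\times T$ with an open subset of $Y$. On this subset $f=\nu(\alpha(x))N(t)$, which is also the multiplier of the element \eqref{e:chart}. Therefore
\[
\Isom(A)\sim Y_1\times\ov G\sim Y_1\times\Aff^{28}.
\]
It remains to show that $Y_1\times\Aff^{27}$ is rational.

We first check that the smooth, geometrically integral hypersurface $A_1=\{a\in A:N(a)=1\}$ is rational. The birational substitution $a=1+b^{-1}$ turns its equation into $N(b+1)=N(b)$, which defines a geometrically integral quadric. The rational map $A\dashrightarrow A_1$, $c\mapsto c^3/N(c)$, is dominant: over $\ov K$, its image contains every element of $A_1$ that lies in a cubic \'etale subalgebra. So the quadric has a dense set of $K$-points, and it is rational.

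Now put
\[
W=\{(y,a)\in Y\times A:\ N(a)=f(y)\}.
\]
For invertible $a$, the similarity $N(a)^{-1}U_a$ has multiplier $N(a)^{-1}$. Hence
\[
(y,a)\longmapsto\bigl(N(a)^{-1}U_a\,y,\ a\bigr)
\]
is an isomorphism from $W$ onto $Y_1\times\{a\in A:N(a)\ne0\}$. On the other hand, over the open subset $X^\circ\times T$ of $Y$, the substitution $a=\alpha(x)m_t(a_1)$ identifies $W$ with $X^\circ\times T\times A_1$. So
\[
Y_1\times\Aff^{27}\sim W\sim X\times T\times A_1 ,
\]
which is rational. Thus $\Isom(A)$ is rational.

\subsection{The indices $\mathrm E^{78}_{7,1}$ and $\mathrm E^{78}_{8,2}$}
Let $\mathcal G$ be a simple group with one of these indices. The simply connected cover of its semisimple anisotropic kernel is $\Isom(A)$, for some Albert division algebra $A$; see \cite{Ti,ACP2,Th4}. Let $\mathcal S$ be a maximal split torus of $\mathcal G$, and let $\mathcal L$ be its centralizer. The big cell and Hilbert's Theorem 90 give
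\[
\mathcal G\sim\Aff^r\times\mathcal L\sim\Aff^r\times\mathcal S\times(\mathcal L/\mathcal S)
\]
for some $r$. The group $\mathcal L/\mathcal S$ has rank $6$, so it is a central quotient of $\Isom(A)$. It is therefore $\Isom(A)$ or $\Str(A)/\Gm$. Both are rational, so $\mathcal G$ is rational. This completes the proof of Theorem \ref{C}.

\end{document}
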